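\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}\newcommand{\bA}{\mathbb A}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}\newcommand{\fm}{\mathfrak m}
\newcommand{\bt}{\mathbf t}\newcommand{\bn}{\mathbf n}\newcommand{\tu}{\widetilde u}
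\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\fl}{fl}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\smallbreak\noindent$\bullet$ \textbf{#1.}}
\allowdisplaybreaks

\title[Collapse of Vlasov-Navier-Stokes flows]{Infinite-time collapse and failure of exponential relaxation for periodic Vlasov-Navier-Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Periodic solutions of the two-dimensional Vlasov-Navier-Stokes system are known to become monokinetic at an algebraic rate, and at an exponential rate if the energy or the distribution function is small enough. We show that exponential relaxation is false for general data. For every particle mass $M>0$, we construct a global smooth solution, with compactly supported distribution function and arbitrarily small energy, whose modulated energy is asymptotic to a positive multiple of $t\exp(-\sqrt{32\pi(1+1/M)\,t}\,)$. Its particle density converges to a Dirac mass in space. The particles form a thin ring, which is compressed for all time by shape oscillations that its own motion sustains.
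\end{abstract}

\maketitle

\section{Introduction}

We consider a cloud of particles immersed in an incompressible viscous fluid that fills the torus $\T^2=\R^2/\Z^2$. The distribution function $f(t,x,v)\ge0$ of the particles, the fluid velocity $u(t,x)$ and the pressure $P(t,x)$ obey the Vlasov-Navier-Stokes system
\begin{equation}\label{VNS}
\left\{\begin{aligned}
&f_t+v\cdot\nabla_xf+\dv_v((u-v)f)=0,\\
&u_t+u\cdot\nabla u-\Delta u+\nabla P=j_f-n_fu,\qquad\dv u=0,
\end{aligned}\right.
\end{equation}
where $n_f=\int f\,dv$ and $j_f=\int vf\,dv$. The mass $M=\int n_f\,dx$ and the mean velocity $u_\infty=(1+M)^{-1}\int(u+j_f)\,dx$ of the mixture are conserved. The \emph{modulated energy} of Choi and Kwon \cite{CK} may be written
\[
\cH=\frac12\int|u-u_\infty|^2dx+\frac12\iint|v-u_\infty|^2f\,dxdv,
\]
and it satisfies
\begin{equation}\label{balance}
\frac{d\cH}{dt}+\int|\nabla u|^2dx+\iint|u-v|^2f\,dxdv=0.
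\end{equation}
Finite-energy weak solutions exist globally \cite{BDGM}. They are unique if $(1+|v|^q)f_0$ is bounded for some $q>4$ \cite{HMMM}.

Their large-time behavior hinges on the particle density. Choi and Kwon \cite{CK} showed that $\cH$ decays exponentially \emph{provided} $n_f$ remains bounded. Han-Kwan, Moussa and Moyano \cite{HMM} proved this bound, in dimensions two and three, when $\cH(0)$ is small in terms of other norms of the data. Their solutions converge exponentially fast to a monokinetic state with bounded density. Baradat, Ertzbischoff and Han-Kwan \cite{BEH} recently revisited this result through a multiphase formulation, again near equilibrium. We refer to \cite{Da,HK,LSZ} for small solutions in the whole space, and to \cite{Te} for a one-dimensional compressible model in which exponential relaxation holds for large data.

Large solutions of \eqref{VNS} were studied by Danchin and Shou \cite{DS}. They proved that all solutions in the uniqueness class satisfy
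\begin{equation}\label{DSrate}
\cH(t)\le C(1+t)^{-c/M}.
\end{equation}
They also obtained exponential decay and a bounded limit density for arbitrary $u_0$, if $\|f_0\|_{L^\infty}$ is small enough. This leaves a basic question. The two-dimensional problem is globally well posed and $\cH$ always tends to zero. Do the density bound and the exponential rate then hold for all data, or at least for smooth ones?

Our goal is to answer this question in the negative. Both properties fail, for every value of the mass and at arbitrarily small energy.

\medbreak\noindent{\bf Notation.}
We identify $\R^2$ with $\mathbb C$. For $\phi\in\bS=\R/2\pi\Z$ we set $\zeta=e^{i\phi}$, write $w=\sum_nw_n\zeta^n$, and denote the mean value over $\bS$ by $\oint$. Unless otherwise stated, curves and their perturbations satisfy $w(-\phi)=\overline{w(\phi)}$, so that the $w_n$ are real. All our constructions respect this symmetry. A dot stands for $\partial_t$, and $Z_\#\fm$ is the image of a measure $\fm$ by a map $Z$. We put $\delta=t^{-1/4}$, and we fix a nondecreasing function $\sigma$ of Gevrey order $2$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac34,\infty)$.

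Let $T$ be a large integer. For functions of $(t,\phi,s)\in[T,\infty)\times\bS\times\R$ and of $(t,\phi)$, respectively, we use the Gevrey norms
\[
|w|_\kappa=\sum_{\beta\in\mathbb N^3}\frac{\|t^\kappa\partial^\beta w\|_{L^\infty}}{\beta!^{10}},\qquad
\|w\|_\kappa=\sum_{k\ge0}\frac{\|t^\kappa\partial_t^kw\|_{L^2(T,\infty;\cG)}}{k!^{10}},
\]
where $\|w\|_\cG^2=\sum_ne^{2g(n)}|w_n|^2$ and $g(n)=10|n|^{1/10}$. Note that $|ww'|_{\kappa+\kappa'}\le|w|_\kappa|w'|_{\kappa'}$. Our parameters are chosen in the order $M,\omega_0,\kappa,K,T$. Constants never depend on $T$. In $C\omega_0$ and $O(\omega_0)$, they depend only on $M$.

\section{Main results}

\begin{theorem}\label{main}
Let $M>0$ and $\eta>0$, and set $\lambda=\sqrt{8\pi(1+1/M)}$. System \eqref{VNS} has a global smooth solution with
\[
0\le f_0\in C_c^\infty(\T^2\times\R^2),\qquad\iint f_0=M,\qquad u_\infty=0,\qquad\cH(0)+\|\nabla u_0\|_{L^2}^2\le\eta,
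\]
that has the following properties as $t\to\infty$, for some constants $c_1,c_2>0$.
\begin{enumerate}
\item[(i)] $\cH(t)\sim c_1\,t\,e^{-2\lambda\sqrt t}$.
\item[(ii)] The diameter of the support of $n_f(t)$ is asymptotic to $c_2e^{-\lambda\sqrt t}$, and $f(t)$ converges weakly to the Dirac mass of weight $M$ at $(x,v)=(0,0)$. In particular, $\|n_f(t)\|_{L^p}\to\infty$ for all $p>1$.
\item[(iii)] $\liminf\|\nabla u(t)\|_{L^\infty}>0$.
\end{enumerate}
\end{theorem}

Thus the smallness assumption of \cite[Theorem 2.2]{DS} cannot be dropped, or replaced by a smallness condition on the mass and the energy alone. Likewise, the energy threshold of \cite{HMM} has to depend on the concentration of $f_0$. The example carries over to two related settings.

\begin{coro}
Global smooth solutions with $\cH(t)\sim c_1te^{-2\lambda\sqrt t}$ and unbounded particle density also exist for \eqref{VNS} on $\T^3$, and for the inhomogeneous system considered in \cite{DS}.
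\end{coro}

\begin{proof}
On $\T^3$, take the velocity $(u,0)$ and the distribution function $f\,e^t\varphi(e^tv_3)$, where $\varphi\in C_c^\infty(\R)$ is an even probability density. This adds $O(e^{-2t})$ to $\cH$. For the inhomogeneous system, take the fluid density equal to $1$.
\end{proof}

Let us describe the mechanism. In two dimensions, a cluster of radius $r$ moving through the fluid at speed $V$ feels a drag of order $V/\log(1/r)$. If $r$ shrinks at the same rate as $V$, then $\log(1/r)$ grows like $\sqrt t$. We therefore need a cluster that compresses itself. Inertial particles accumulate where strain dominates rotation (Maxey \cite{Mx}), and a prescribed oscillating strain can trap them (Marshall \cite{Ma}). Here the particles must produce that strain themselves. A uniform circular ring translates rigidly in Stokes flow. The linearization about it turns out to be a \emph{backward shift} on Fourier modes, so that it has oscillating solutions of every small frequency. A suitable superposition of two of them, of amplitude $t^{-1/4}$, reduces both the radius of the ring and its relative thickness.

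The proof has four parts.
\begin{itemize}
\item[---] In Section \ref{s:ring} we solve the equation of an infinitely thin ring to all orders in $t^{-1/4}$, and we show that nearby layers of particles are drawn to it.
\item[---] In Section \ref{s:lin} we construct a right inverse of the linearized equation. There is no exponential dichotomy, because the essential spectrum crosses the imaginary axis. We build into the ring a slow drift that gives the right sign to a commutator, as in the theory of local solvability \cite[Chapter XXVI]{Ho}.
\item[---] In Section \ref{s:thick} we give the ring a positive thickness and couple it with the Navier-Stokes equations, up to an error $O(e^{-t^{3/2}})$. The Gevrey estimates come from translation invariance and holomorphic dependence, in the spirit of Angenent \cite{An}.
\item[---] In Section \ref{s:exact} we spread the particles in velocity and remove the error. The trajectories are solved from $t=\infty$, as in scattering constructions such as \cite{CM}, and the fluid is solved forward in time.
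\end{itemize}

\begin{remark}
We do not claim that these solutions are stable, and exponential relaxation may well hold for generic data. We also leave open where the slowest possible decay lies between \eqref{DSrate} and Theorem \ref{main}\,{\rm(i)}.
\end{remark}

\section{The thin ring}\label{s:ring}

\subsection{The ring equation}
The periodic Oseen kernel is
\[
\mathsf O(\tau,x)=\sum_{k\in\Z^2\setminus0}e^{-4\pi^2|k|^2\tau+2\pi ik\cdot x}\Bigl(\Id-\frac{k\otimes k}{|k|^2}\Bigr).
\]
Its time integral is the periodic Stokeslet. Hence, by the symmetries of the square, we have $8\pi\mathsf O(\tau,0)=\mathsf k(\tau)\Id$ for a scalar function $\mathsf k$ and, near $x=0$,
\begin{equation}\label{stokeslet}
8\pi\int_0^\infty\mathsf O(\tau,x)\,d\tau=\Phi(x)+c_0\Id+\Phi_1(x),\qquad\Phi(z)b=-b\log|z|^2+\bar b\,\frac z{\bar z},
\end{equation}
with $c_0\in\R$, $\Phi_1$ smooth and $\Phi_1(0)=0$.

A trajectory $Z$ obeys $\ddot Z+\dot Z=u(t,Z)$, and exerts the force $-\ddot Z$ per unit mass on the fluid. Suppose that the mass $M$ is spread uniformly in $\phi$ along a small curve $Z^\flat(t,\phi)$. Set $m=M/8\pi$ and $F=-m\ddot Z^\flat$. We shall prove in Section \ref{s:thick} that the fluid velocity on the curve is close to
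\begin{equation}\label{uflat}
u^\flat=\oint\Phi\bigl(Z^\flat-Z^\flat(\phi')\bigr)F(\phi')\,d\phi'+c_0\oint F+\int_0^\infty\!\mathsf k(\tau)\oint\bigl(F(t-\tau)-F(t)\bigr)d\tau-M\oint\dot Z^\flat.
\end{equation}
The force will be switched on by a factor $\sigma(t-T/2)$, which is understood in the memory term. For $t\ge T$ its effect is exponentially small.

Define $r_0$ by $c_0+1/m-2\log r_0=2$, and put
\[
r=r_0e^{-\lambda\sqrt t},\qquad Dw=r^{-1}\partial_t(rw)=\dot w-\tfrac12\lambda\delta^2w,\qquad\cI\omega=r^{-1}\int_t^\infty r\omega\,dt'.
\]
We look for a curve of the form
\begin{equation}\label{ansatz}
Z^\flat=x_c+rY,\qquad x_c=-m^{-1}r\,\cI^2\omega,\qquad\oint Y=0,
\end{equation}
with $Y$ close to $\zeta$ and $\omega(t)$ real, close to a small constant $\omega_0>0$. Then $F=rb$ with $b=\omega-mD^2Y$. Since $\lambda^2=(1+M)/m$, we find $\ddot Z^\flat+\dot Z^\flat-u^\flat=r\,\cE(Y,\omega)$, where
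\begin{equation}\label{ring}
\cE(Y,\omega)=(D^2+D)Y-S[Y]b-\cC\omega-\cK\omega.
\end{equation}
Here $S[Y]b=\oint\Phi(Y-Y(\phi'))b(\phi')\,d\phi'$ and, with $\Lambda=2\lambda\sqrt t+2$,
\[
\cC\omega=\Lambda\omega-\lambda^2\cI\omega,\qquad\cK\omega=\int_0^\infty\mathsf k(\tau)\Bigl(\frac{r(t-\tau)}{r(t)}\,\omega(t-\tau)-\omega(t)\Bigr)d\tau.
\]
One checks that $D\cC\omega=\Lambda\dot\omega$. As $D$ is injective on functions of polynomial growth, $\cC1=0$, and a right inverse of $\cC$ on decaying functions is
\begin{equation}\label{Cinv}
\cC^{-1}F=\frac F\Lambda+\lambda^2\int_t^\infty\frac F{\Lambda^2}\,dt'.
\end{equation}

The function $S[Y]b$ is the trace of the single-layer potential $\oint\Phi(y-Y(\phi'))b(\phi')\,d\phi'$. This field is divergence free, so its flux through the curve vanishes. With $D_2=\partial_t-\lambda\delta^2$, this gives
\begin{equation}\label{flux}
\sum_nnY_n\,\cE(Y,\omega)_n=\cA(Y):=\tfrac12(D_2^2+D_2)\sum_nnY_n^2-\sum_nn(DY_n)^2.
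\end{equation}
Let $A^-$ and $A^+$ be the interior and exterior traces of the gradient of the potential. Let $Y'=\partial_\phi Y$, and let $\bt=Y'/|Y'|$ and $\bn=-i\bt$ be the tangent and the outer normal. The force per unit length is $4b/|Y'|$, so the classical jump relation \cite[Chapter 3]{La} yields
\begin{equation}\label{jump}
A[Y,b]:=(1-\sigma(s))A^-+\sigma(s)A^+=A^--4\sigma(s)\frac{b\cdot\bt}{|Y'|}\,\bt\otimes\bn.
\end{equation}
This traceless matrix is the velocity gradient seen by a layer of particles that encloses the fraction $\sigma(s)$ of the mass.

\subsection{Oscillations of the circle}
The derivative of $S$ with respect to the curve is
\begin{equation}\label{Sprime}
(S'[Y]w)b=\oint\Bigl(-b(\phi')(\rho+\bar\rho)+\bar b(\phi')\frac{Y-Y(\phi')}{\bar Y-\bar Y(\phi')}(\rho-\bar\rho)\Bigr)d\phi',\qquad\rho=\frac{w-w(\phi')}{Y-Y(\phi')}.
\end{equation}
For $Y=\zeta$ the fraction in the integral is $-\zeta e^{i\phi'}$. We get $S[\zeta]\zeta^n=\zeta^n/|n|$ for $n\ne0,1$, and $S[\zeta]1=S[\zeta]\zeta=0$. Expanding $\rho$ as a geometric sum, we find that $Lw:=(S'[\zeta]w)1$ satisfies
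\begin{equation}\label{L}
L\zeta=-2,\qquad L\zeta^n=-\zeta^{n-1}-\zeta^{1-n}+\zeta^{3-n}\ \ (n\ge2),\qquad L\zeta^{-n}=\zeta^{1-n}\ \ (n\ge1).
\end{equation}
The linearization of $\cE$ in $Y$ at $(\zeta,\omega_0)$ and $t=\infty$ is
\[
\cP_0=(1+mS[\zeta])\partial_t^2+\partial_t-\omega_0L.
\]
Suppose that $w_n$ and $w_{-n}$ have complex amplitudes $p_n$ and $q_n$ at the time frequency $k\omega_0$. Then the nonconstant modes of $\omega_0^{-1}\cP_0w$ have amplitudes
\begin{equation}\label{rec}
(ik-k^2\omega_0)p_1,\qquad z_np_n+p_{n+1}\ \ (n\ge2),\qquad z_nq_n-q_{n+1}+p_{n+1}-p_{n+3}\ \ (n\ge1),
\end{equation}
where $z_n=ik-k^2\omega_0(1+m/n)$.

If $w=p(\zeta)+q(\bar\zeta)$ with $p(z)=O(z^2)$, the Stokes flow in the unit disc with boundary value $w$ is $V_w=p(z)+q(\bar z)+(1-|z|^2)p'(\bar z)/\bar z$. On the circle,
\begin{equation}\label{det}
-\det\nabla V_w=|\partial_{\bar z}V_w|^2-|\partial_zV_w|^2=|q'(\zeta)-\bar\zeta^2p'(\zeta)|^2-4(\im p'(\zeta))^2.
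\end{equation}
For a time-periodic $\xi$ with $\xi_0=\xi_1=0$, we denote time averages by $\langle\cdot\rangle$ and set
\[
\gamma_0=-\Bigl\langle\sum_nn\dot\xi_n^2\Bigr\rangle,\qquad\gamma_1=-\langle\det\nabla V_{\dot\xi}(\zeta)\rangle,\qquad\gamma_2=4\omega_0\sin\phi\,\langle\re(\partial_\zeta\xi)\im(\partial_\zeta\dot\xi)\rangle.
\]
The number $\gamma_0$ will govern the contraction of the enclosed area. The function $\gamma_1+\sigma\gamma_2$ will govern that of the area occupied by the particles.

\begin{lemma}\label{l:osc}
There are an irrational $k'>0$ and $c>0$ such that the following holds for small $\omega_0$. There is a function $\xi$, analytic in $\phi$ and a trigonometric polynomial in $\theta=k'\omega_0t$, such that $\langle\xi\rangle=0$, $\xi_0=\xi_1=0$, $\cP_0\xi$ is independent of $\phi$, and
\begin{equation}\label{gap}
\gamma_0=\lambda/2,\qquad\gamma_1+\sigma\gamma_2\ge\gamma_0+c\quad\hbox{for all }\phi\in\bS,\ \sigma\in[0,1].
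\end{equation}
Moreover, $\omega_0\xi$ and its derivatives in $(\theta,\phi)$ stay bounded as $\omega_0\to0$.
\end{lemma}

\begin{proof}
Let $0<k<1/2$ and $p_1=0$. For any $(p_2,q_1)$, equating \eqref{rec} to zero defines exponentially decaying sequences. With $\vartheta=k\omega_0t$, we obtain the solution
\[
\xi=\frac{\sqrt2}{k\omega_0}\bigl(p(\zeta)+q(\bar\zeta)\bigr),\qquad p(z)=\sum\re(p_ne^{i\vartheta})z^n,\quad q(z)=\sum\re(q_ne^{i\vartheta})z^n.
\]
Since $\gamma_2$ is the product of $\sin\phi$ and an odd function, $\gamma_2/\sin^2\phi$ is smooth. This function, $\gamma_0$ and $\gamma_1$ are continuous in $\omega_0$ up to $0$. We may therefore compute with $z_n=ik$.

For $(p_2,q_1)=(1,0)$ we get $p_n=(-ik)^{n-2}$, $q_n=(1+k^2)p_n$ for even $n$, and $q_n=0$ for odd $n$. Thus $\gamma_0=\sum n(|q_n|^2-|p_n|^2)=k^2+O(k^4)$. Up to $O(k^3)$,
\begin{align*}
p'&=(2\zeta-4k^2\zeta^3)\cos\vartheta+3k\zeta^2\sin\vartheta,\\
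q'-\bar\zeta^2p'&=\bigl(4i\sin\phi+k^2(6\zeta-4\zeta^3)\bigr)\cos\vartheta-3k\sin\vartheta.
\end{align*}
By \eqref{det}, again up to $O(k^3)$,
\[
\gamma_1=k^2\bigl(9+48\sin^2\phi+32\sin\phi\sin3\phi-36\sin^22\phi\bigr)=k^2(9+16\sin^4\phi).
\]
Fix a small irrational $k$. This first solution then satisfies $\gamma_0>0$, $\gamma_1-\gamma_0\ge7k^2$ and $|\gamma_2|\le C_k\sin^2\phi$.

For $(p_2,q_1)=(0,1)$ and a frequency $k'$ we get $p_n=0$ and $q_n=(ik')^{n-1}$. Then $\gamma_0$ and $\gamma_1$ are $1+O(k')$. Since $\partial_\zeta\,q(\bar\zeta)=-\bar\zeta^2\cos\vartheta+2k'\bar\zeta^3\sin\vartheta+O(k'^2)$, we also have $\gamma_2=(8+O(k'))\sin^2\phi$.

Take $k'=k/l$ with $l$ a large integer, and add $\sqrt{C_k}$ times the second solution to the first. The two frequencies differ, so the quantities $\gamma_i$ add up. The sum has $\gamma_0>0$, $\gamma_2\ge C_k\sin^2\phi$ and $\gamma_1-\gamma_0\ge6k^2$. It remains to multiply it by a constant.
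\end{proof}

\subsection{A formal solution}
We use formal series $\sum_j\delta^jF^j(\theta,\phi)$ whose coefficients are trigonometric polynomials in $\theta$ and analytic in $\phi$. On such series, $\partial_t=k'\omega_0\partial_\theta-\frac14\delta^5\partial_\delta$. Each operator above maps truncated series to functions that have an asymptotic expansion of the same kind in the norms $|\cdot|_\kappa$. This follows from Lemma \ref{l:analytic} for $S$ and $A$, from Taylor's formula in $\tau$ for $\cK$, and from integration by parts for $\cI$ and $\cC^{-1}$. (The operator $\cI$ may lower the order by two.)

\begin{lemma}\label{l:formal}
The equation $\cE(Y,\omega)=0$ has a formal solution with $\oint Y=0$ and
\[
Y=\zeta+\delta(\zeta+\xi)+O(\delta^2),\qquad\omega=\omega_0(1+2\delta)+O(\delta^2).
\]
\end{lemma}

The term $\delta\zeta$ is the drift that will be used in Section \ref{s:lin}.

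\begin{proof}
The constant mode of the equation holds if
\[
\omega=\omega_0-\cC^{-1}\Bigl(\cK\omega+\oint S[Y]b\Bigr).
\]
By \eqref{Cinv}, $\cC^{-1}(\delta^jF(\theta))=\delta^j\langle F\rangle/j+O(\delta^{j+2})$ for $j\ge1$. The term of order $j$ of $\cK(\delta^jF(\theta))$ has zero average, and the next one is of order $j+2$. Hence $\omega^j$ equals $-\omega_0\langle\oint LY^j\rangle/j$ plus terms depending on coefficients of lower order. For $Y^1=\zeta+\xi$, this gives $\omega^1=2\omega_0$.

At order $j$, the nonconstant modes read $\cP_0Y^j=F^j$ modulo constants, where $F^j$ depends on coefficients of lower order and $F^1=0$. We solve \eqref{rec} for each harmonic, first for $(p_n)_{n\ge2}$ and then for $(q_n)$. We use the forward recursion if $|z_\infty|<1$, and the recursion from $n=\infty$ otherwise. Both preserve exponential decay in $n$. The only obstruction is the time average of the mode $n=1$.

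By \eqref{flux}, once the lower orders are solved, this obstruction is the average of the coefficient of $\delta^j$ in $\cA(Y)$. For $j=2$ it equals $\gamma_0-\lambda/2=0$. For $j\ge3$ it depends on $Y^{j-1}$ only through $-2\langle\sum n\dot\xi_n\dot Y_n^{j-1}\rangle$. Adding $a\xi$ to $Y^{j-1}$ preserves the previous equations and changes the obstruction by $a\lambda$. So we can cancel it.
\end{proof}

Let $(Y_*,\omega_*)$ be this solution truncated at a large order $K$, and let $b_*=\omega_*-mD^2Y_*$. Then $\cE_*=\cE(Y_*,\omega_*)$ is $O(\delta^{K-1})$, in a fixed complex neighborhood of $\bS$ and also in the sense that
\begin{equation}\label{Estar}
|\cE_*|_{K/4-1}\lesssim1.
\end{equation}

\subsection{Contraction of the thickness}
An infinitesimal separation $rW$ between two layers obeys $(D^2+D)W=AW$. We need a decaying solution that is transversal to the ring.

\begin{lemma}\label{l:thick}
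Let $\omega_0$ be small. There are a matrix $B$, a scalar $h>0$ and a vector $U_*$, defined for large $t$ and $(\phi,s)\in\bS\times\R$, with the following properties.
\begin{enumerate}
\item[(i)] $B=4\omega_0\sigma(s)\sin\phi\;(i\zeta)\otimes\zeta+O(\delta)$, and $A_*:=\dot B+B+B^2$ satisfies $|A_*-A[Y_*,b_*]|_{K/4-1}\lesssim1$.
\item[(ii)] $Y_*'$ and $hU_*$ solve $DW=BW$. Moreover, $\det(U_*,Y_*')=1$ and $|\partial^\beta U_*|_{-1/2}\le C_\beta$.
\item[(iii)] $e^{-C\sqrt t}\le h\le e^{-2c\sqrt t}$ and $|\partial^\beta h|\le(C\sqrt t)^{|\beta|}\beta!^2h$, with $c>0$.
\item[(iv)] The operator $\cL_hU=h^{-1}(D^2+D-A_*)(hU)$ annihilates $U_*$. For $\kappa\ge1$ and large $T$, it has a linear right inverse with $|\cL_h^{-1}F|_\kappa\lesssim|F|_{\kappa+3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A=\sum\delta^jA^j$ be the series \eqref{jump} for the formal solution. The interior flow vanishes at order zero, so $A^0=4\omega_0\sigma\sin\phi\,(i\zeta)\otimes\zeta$ has square zero. As $\omega_0$ is small, $\dot B+B+B^2=A$ has a unique formal solution with $B^0=A^0$. Its coefficients are analytic in $\sigma\in[0,1]$, and
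\begin{equation}\label{factor}
D^2+D-A=(D+1+B)(D-B).
\end{equation}
Differentiating $\cE=0$ in $\phi$ gives $(D^2+D-A)Y'=0$. The first factor in \eqref{factor} is injective on formal series, hence $DY'=BY'$.

We now compute $\nu:=\tr B+\lambda\delta^2$. Write $Y'=i\zeta e^{\ell+i\psi}$, and let $B_{ij}$ be the entries of $B$ in the frame $(\bt,\bn)$. Then $B_{11}=\dot\ell-\lambda\delta^2/2$ and $B_{21}=-\dot\psi$. Since $\tr A=0$,
\[
(\partial_t+1)\tr B=-B_{11}^2-B_{22}^2-2B_{21}B_{12}.
\]
At order zero only $B_{12}$ is nonzero, and it does not depend on time. Also $\langle B_{21}\rangle=O(\delta^5)$. Therefore $\nu^0=\langle\nu^1\rangle=0$, and
\[
\langle\nu^2\rangle=\lambda-\bigl\langle(B_{11}^1)^2+(B_{22}^1)^2+2B_{21}^1B_{12}^1\bigr\rangle,
\]
where $\nu^j$ and $B^j_{kl}$ are the coefficients of $\delta^j$. As $\omega_0\to0$, we have $\omega_0\xi=O(1)$, $\dot\xi=O(1)$ and $\ddot\xi=O(\omega_0)$. Thus $A^1=O(1)$ and $B^1=A^1+O(\omega_0)$. Up to a constant, the interior flow has boundary value $(D^2+D)Y$, so the coefficient of $\delta$ in $A^-$ is $\nabla V_{\dot\xi}+O(\omega_0)$. The jump in \eqref{jump} contributes only to the entry $12$. Its coefficient of $\delta$ is
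\[
4\sigma\omega_0\bigl(\cos\phi\,\im\partial_\zeta\xi-\sin\phi\,\re\partial_\zeta\xi\bigr)+O(\omega_0).
\]
Since $B_{21}^1=-\im\partial_\zeta\dot\xi$, we conclude from \eqref{gap} that
\begin{equation}\label{nu}
\langle\nu^2\rangle=2(\gamma_0-\gamma_1-\sigma\gamma_2)+O(\omega_0)\le-c.
\end{equation}

Truncate $B$ at order $K$ and add $(DY_*'-BY_*')\otimes Y_*'/|Y_*'|^2=O(\delta^K)$ to it. Then (i) holds and $DY_*'=BY_*'$ exactly. Redefine $\nu$ with this $B$ and set $h=\exp\int^t\nu$. For $t'\ge t$, put $x=\sqrt{t'}-\sqrt t$. By \eqref{nu}, $\log(h(t')/h(t))\le C-cx$, and this logarithm has size $O(1+x)$ in the Gevrey class of order $2$. After decreasing $c$, the Fa\`a di Bruno formula gives (iii) and
\[
\bigl|\partial_{\phi,s}^\beta\bigl(h(t')/h(t)\bigr)\bigr|\le C^{|\beta|+1}\beta!^3e^{-cx}.
\]
With Lemma \ref{l:ode} for time derivatives, we deduce that $\cI_hF=h^{-1}\int_t^\infty hF$ satisfies $|\cI_hF|_{\kappa-1/2}\lesssim|F|_\kappa$. The same holds with any fixed number of additional derivatives, and for $\cI$.

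Let $N=-iY_*'/|Y_*'|^2$. Since $\det(hN,Y_*')=h$ and $D_2h=h\tr B$, we have $(D-B)(hN)=haY_*'$ for a bounded scalar $a$. Then $U_*=N+(\cI_ha)Y_*'$ satisfies (ii).

For (iv) we use \eqref{factor} with $A_*$. After conjugation by $h$, the first factor is $\partial_t+1$ plus a matrix whose norm $|\cdot|_0$ is at most $C\omega_0$. We invert it forward from $T$. The second factor maps $a_1Y_*'+a_2U_*$ to $(\dot a_1+\nu a_1)Y_*'+\dot a_2U_*$. We invert it by means of $-\cI_h$ and $-\int_t^\infty$.
\end{proof}

\section{The linearized ring equation}\label{s:lin}

The derivative of $\cE$ with respect to $Y$ at $(Y_*,\omega_*)$ is
\[
\cP w=(1+mS[Y_*])D^2w+Dw-(S'[Y_*]w)b_*.
\]
Let $\Pi$ be the projection that removes the Fourier modes $0$ and $1$.

\subsection{The shape modes}

\begin{prop}\label{p:shape}
Let $\omega_0$ be small and $T$ large. For every $F=\Pi F$ there is $w=\Pi w$, depending linearly on $F$, such that
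\[
\Pi\cP w=F\quad\hbox{and}\quad\|(w,\dot w,\ddot w)\|_\kappa\lesssim\|\partial_\phi F\|_\kappa.
\]
\end{prop}

\begin{proof}
We shall prove a lower bound for the adjoint operator.

\step{Step 1: A first-order system}
Let $H(\phi,\phi')$ be analytic, $\zeta'=e^{i\phi'}$ and $H_1=(H(\phi,\phi')-H(\phi,\phi))/(\zeta-\zeta')$. Then
\[
\oint H\,\frac{w-w(\phi')}{\zeta-\zeta'}\,d\phi'=H(\phi,\phi)\sum_{n\ge1}w_n\zeta^{n-1}+w\oint H_1\,d\phi'-\oint H_1w(\phi')\,d\phi'.
\]
By \eqref{Sprime}, $(S'[Y_*]w)b_*$ is a sum of such terms and of their conjugates. Next, $S[Y_*]-S[\zeta]$ has an analytic kernel of size $O(\delta)$, and $S[\zeta]$ is nonnegative of order $-1$. So $1+m\Pi S[Y_*]$ is invertible on the range of $\Pi$, and its inverse is the identity up to order $-1$.

Take as unknown $\mathbf w=\sum_{n\ge1}(w_n,w_{-n},Dw_n,Dw_{-n})\zeta^n$, with $w_1=0$, and allow complex coefficients. The equation becomes $\dot{\mathbf w}=\bA(t)\mathbf w+\mathbf F$. Up to an operator that gains one derivative in $\cG$, uniformly in $t$, $\bA$ is the multiplication by a matrix
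\[
a=a^0(\phi)+\delta a^1(\theta,\phi)+\delta^2a^2(\theta,\phi)+O(\delta^3)
\]
that is holomorphic in $\phi$ in a fixed strip. By \eqref{L},
\[
a^0=\begin{pmatrix}0&\Id\\\omega_0\mathsf l&-\Id\end{pmatrix},\qquad\mathsf l=\begin{pmatrix}-\bar\zeta&0\\\bar\zeta^3-\bar\zeta&\bar\zeta\end{pmatrix}.
\]
Since $\langle\xi\rangle=0$, the average of $a^1$ is that of a circle of radius $1+\delta$ with $b=\omega_0(1+2\delta)$. For this circle, $(S'[Y]w)b=\frac{1+2\delta}{1+\delta}\omega_0Lw$. Hence $\langle a^1\rangle=\omega_0\partial_{\omega_0}a^0$.

\step{Step 2: Averaging}
The eigenvalues of $a^0$ are the roots of $\mu(\mu+1)=\pm\omega_0\bar\zeta$. They are $\mu_\pm=\pm\omega_0\bar\zeta+O(\omega_0^2)$ and $-1-\mu_\pm$. The difference of two of them has either real part close to $\pm1$, or modulus $2\omega_0+O(\omega_0^2)$. As $2/k'\notin\Z$, it never belongs to $ik'\omega_0\Z$. We may thus diagonalize $a^0$, and then remove the off-diagonal and the oscillating terms of orders $\delta$ and $\delta^2$ by two averaging steps. This produces a bounded, boundedly invertible analytic matrix $\mathsf G(t,\phi)$ such that $\mathsf G^{-1}(\partial_t-a)\mathsf G$ is diagonal up to $O(\delta^3)$. Its diagonal entries are $\partial_t-\mu$, where
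\[
\mu=\mu_0(\phi)+\delta\mu_1(\phi)+\delta^2\mu_2(\phi),\qquad\mu_1=\omega_0\partial_{\omega_0}\mu_0=\frac{\mu_0(\mu_0+1)}{2\mu_0+1},
\]
and $\mu_0$ is an eigenvalue of $a^0$. If $\mu_0=iy$ with $y$ real, then $y\ne0$ and $\re\mu_1=y^2/(1+4y^2)>0$. Consequently, for some $C_1$ and $c>0$,
\begin{equation}\label{sign}
|\partial_\phi\mu_0|\ge c\quad\hbox{and}\quad4C_1(\re\mu_0)^2+\re\mu_1\ge c\quad\hbox{on }\bS.
\end{equation}

\step{Step 3: A commutator estimate}
Extend $g$ smoothly to $\R$, keeping its formula for $|n|\ge1$, and let $e^g$ be the corresponding Fourier multiplier. The operator $E=e^g\mu e^{-g}$ has the symbol
\[
\sum_k\widehat\mu(k)\,e^{ik\phi}e^{g(n+k)-g(n)}=\mu-ig'(n)\partial_\phi\mu\quad\hbox{modulo }S^{-9/5}_{1,0}.
\]
The symbol of $[E,E^*]$ is therefore $-2g''(n)|\partial_\phi\mu|^2$ modulo $S_{1,0}^{-14/5}$. Note that $-g''(n)=\frac9{10}|n|^{-19/10}$.

Let $\psi\in C_c^\infty((T,\infty)\times\bS)$, and write $[\psi]_s$ for its norm in $L^2_tH^s_\phi$. G\aa rding's inequality gives
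\[
([E,E^*]\psi,\psi)\ge c[\psi]_{-19/20}^2-C[\psi]_{-1}^2.
\]
For $Q=\partial_t-E$, we have $Q+Q^*=-(E+E^*)$ and $[Q,Q^*]=[E,E^*]-\dot E-\dot E^*$. Hence
\[
4[Q^*\psi]_0^2\ge[(E+E^*)\psi]_0^2-2((\dot E+\dot E^*)\psi,\psi)+2([E,E^*]\psi,\psi).
\]
For large $T$, the first term on the right is at least $C_1[t^{-5/8}(E+E^*)\psi]_0^2$. Moreover, $-4\dot\mu=t^{-5/4}(\mu_1+2\delta\mu_2)$, and $E-\mu$ has negative order. By \eqref{sign} and interpolation, the first two terms are together at least $c[t^{-5/8}\psi]_0^2-C[\psi]_{-1}^2$. We obtain
\begin{equation}\label{carleman}
[\psi]_{-19/20}+[t^{-5/8}\psi]_0\lesssim[Q^*\psi]_0+[\psi]_{-1}.
\end{equation}

This inequality is stable under conjugation by $e^g\mathsf Ge^{-g}$. It is also stable under perturbations of order $-1$, and under bounded perturbations of size $\delta^3=t^{-3/4}$ or $\kappa/t$. On functions with spectrum in $n\ge1$, the part of $(e^gae^{-g})^*$ that leaves the space of unknowns is smoothing. So \eqref{carleman} holds on that space for
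\[
Q=t^\kappa e^g(\partial_t-\bA)e^{-g}t^{-\kappa},
\]
which is the meaning of $Q$ from now on.

\step{Step 4: The low frequencies}
Let $\bA_\infty$ be the limit of $e^g\bA e^{-g}$ as $t\to\infty$. It corresponds to $\Pi\cP_0$. By \eqref{rec}, it preserves each space $\{n\le n_1\}$, and its eigenvalues there are real. It is also \emph{onto} on finitely supported sequences, because $\Pi L$ is.

Fix a basis vector $\mathbf e$ and $\varepsilon>0$. For real $\tau$ with $|\tau|\ge\varepsilon$, we can write $\mathbf e=(i\tau-\bA_\infty)\mathbf v_\tau$, with $\mathbf v_\tau$ bounded in a fixed finite-dimensional space. For $|\tau|<\varepsilon$, we write $\mathbf e=(i\tau-\bA_\infty)\mathbf v-i\tau\mathbf v$, with $\mathbf v$ finitely supported and independent of $\varepsilon$. On these vectors, $Q-(\partial_t-\bA_\infty)$ is $O(\delta)$ in $H^1$. Plancherel's theorem in time gives
\[
\|(\psi,\mathbf e)\|_{L^2_t}\le C_{\mathbf e}\,\varepsilon[\psi]_{-1}+C_{\mathbf e,\varepsilon}\bigl([Q^*\psi]_0+T^{-1/4}[\psi]_{-1}\bigr).
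\]
In \eqref{carleman}, the contribution of the modes $n>n_0$ to $[\psi]_{-1}$ is absorbed by the left side if $n_0$ is large. We treat the other modes with the last inequality, choosing $\varepsilon$ small and then $T$ large. Thus $[\psi]_{-1}\lesssim[Q^*\psi]_0$.

By the Riesz representation theorem, $Q$ has a bounded linear right inverse from $L^2_tH^1_\phi$ to $L^2_tL^2_\phi$. We take the real part of the solution, and we bound its time derivatives by Lemma \ref{l:ode}.
\end{proof}

\subsection{The area and the center of mass}
Let $\cJ$ be the smoothing operator of Lemma \ref{l:J}, and set
\[
\cL(w,\varpi)=\cP w-S[Y_*]\varpi-\cC\varpi-\cK\cJ\varpi.
\]
Except for $\cJ$, this is the derivative of $\cE$ at $(Y_*,\omega_*)$.

\begin{prop}\label{p:lin}
If $\kappa$, $K$ and $T$ are large, $\cL$ has a linear right inverse $F\mapsto(w,\varpi)$ such that $\oint w=0$ and
\[
\|w\|_\kappa+\|\varpi\|_\kappa\lesssim\|(F,\partial_\phi F)\|_{\kappa+1/4}.
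\]
\end{prop}

\begin{proof}
Let $\fl F=\sum nY_{*n}F_n$. A function $F$ is determined by $\Pi F$, $\fl F$ and $\oint F$. We use the norm
\[
N(F)=\|\partial_\phi\Pi F\|_\kappa+\|\fl F\|_{\kappa+1/4}+\Bigl\|\oint F\Bigr\|_\kappa.
\]
By a Neumann series, it suffices to solve the equation up to an error of norm $N(F)/2$. Differentiating \eqref{flux} gives
\begin{equation}\label{linflux}
\fl\cP w=(D_2^2+D_2)\sum nY_{*n}w_n-2\sum n\,DY_{*n}\,Dw_n-\sum nw_n\cE_{*n}.
\end{equation}

\step{Step 1: The shape}
Let $w^a$ solve $\Pi\cP w^a=\Pi F$ as in Proposition \ref{p:shape}. Since $w_1^a=0$ and $Y_{*n}=O(\delta)$ for $n\ne1$, \eqref{linflux} shows that $G=\fl(F-\cP w^a)$ satisfies $\|G\|_{\kappa+1/4}\lesssim N(F)$.

\step{Step 2: The area}
We produce $G$ by modulating the amplitude of $\xi$. For a small $\varepsilon>0$, solve
\[
\ddot\alpha+\dot\alpha+\varepsilon\lambda\alpha=\varepsilon G,\qquad\alpha(T)=\dot\alpha(T)=0.
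\]
The kernel of $G\mapsto\alpha$ is positive, with integral $1/\lambda$. If $T$ is large in terms of $\varepsilon$, then, in the norm $\|\cdot\|_{\kappa+1/4}$ and uniformly in $\varepsilon$,
\[
\alpha=O(N(F)),\qquad(\dot\alpha,\ddot\alpha)=O(\varepsilon N(F)).
\]
The function $\Gamma=-2\sum n\dot\xi_n^2$ has average $\lambda$. Let $\chi$ be a periodic solution of $\ddot\chi+\dot\chi=\lambda-\Gamma$. Set $w^b=\delta^{-1}\alpha\xi+\alpha_1\zeta$, where $\alpha_1$ is defined by
\[
\sum nY_{*n}w_n^b=\alpha(\varepsilon^{-1}+\chi).
\]
Write $\approx$ for equality up to $(C\varepsilon+C_\varepsilon T^{-1/4})N(F)$. As $DY_*=\delta\dot\xi+O(\delta^2)$, \eqref{linflux} gives, in $\|\cdot\|_{\kappa+1/4}$,
\[
\fl\cP w^b\approx(G-\lambda\alpha)+\alpha(\lambda-\Gamma)+\alpha\Gamma=G.
\]
Furthermore, $\Pi\cP_0\xi=0$, $\Pi\cP_0(\alpha_1\zeta)=0$ and $\cP-\cP_0=O(\delta)$. Hence $\|\partial_\phi\Pi\cP w^b\|_\kappa\approx0$.

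\step{Step 3: The center of mass}
Apply the two bounds in \eqref{KJ} to the two terms of \eqref{Cinv}, with Hardy's inequality for the second one. We find that $\cK\cJ\cC^{-1}$ has norm $O(T^{-1/4}+\kappa^{-1})$ for $\|\cdot\|_\kappa$. Thus $\cC+\cK\cJ$ has a bounded right inverse. With $w=w^a+w^b$, solve $(\cC+\cK\cJ)\varpi=\oint(\cP w-F)$. The remaining term $S[Y_*]\varpi$ has zero flux, and it is $\approx0$ since $S[Y_*]1=O(\delta)$.

We conclude by choosing $\varepsilon$ small and then $T$ large.
\end{proof}

\section{The thick ring}\label{s:thick}

Let $\cB$ be the set of $(w,\varpi,U)$ with $\oint w=0$ and $\|w\|_\kappa+\|\varpi\|_\kappa+|U|_{\kappa/2}\le1$. To such a triple we associate $Y=Y_*+\cJ w$, $\omega=\omega_*+\cJ\varpi$, the curve $Z^\flat$ of \eqref{ansatz}, and
\begin{equation}\label{Z}
Z=Z^\flat+Z^\sharp,\qquad Z^\sharp=r\int_0^sh\,(U_*+\cJ U)\,ds',\qquad\varrho=M\sigma(t-T/2)\,\sigma'(s).
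\end{equation}
These functions are defined for $t\ge T/4$. Let $u$ vanish for $t\le T/2-1$ and solve
\begin{multline}\label{mild}
u(t,x)=-\int\!\!\oint\varrho\dot Z\,d\phi\,ds-\int_0^\infty\!\!\int\!\!\oint\mathsf O\bigl(\tau,x-Z(t-\tau)\bigr)(\varrho\ddot Z)(t-\tau)\,d\phi\,ds\,d\tau\\
-\int_0^\infty\mathsf O(\tau)*\dv(u\otimes u)(t-\tau)\,d\tau.
\end{multline}
For $t\ge T$, this is the Navier-Stokes system with force $-Z_\#(\ddot Z\fm)$, where $d\fm=M\sigma'(s)\,ds\,d\phi/2\pi$.

\subsection{The response of the fluid}
Let $\chi_0(s)=\sigma(s+1)\sigma(2-s)$, which equals $1$ on $[0,1]$.

\begin{prop}\label{p:fluid}
If $\kappa$ and $T$ are large, $u$ is well defined, and
\[
R_0=r^{-1}\chi_0\,(u\circ Z-u^\flat),\qquad R_1=\chi_0\,(\nabla u\circ Z-A[Y,b])
\]
are bounded by $1$ and $1$-Lipschitz on $\cB$ for the norm $|\cdot|_{2\kappa}$.
\end{prop}

\begin{proof}
Fix an integer $j\ge T$. We regard $z=(Z^\flat,Z^\sharp,\varrho)$ as a free variable, with no symmetry. Its components are functions on $[T/2-1,j+1]\times\bS\times[-2,3]$. We require that $Z^\flat$ be independent of $s$, and that $\varrho$ be independent of $\phi$ and vanish at the initial time. With $c$ as in Lemma \ref{l:thick}, set
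\[
\|z\|=\sup\,t^2\biggl(\frac{|\partial_sZ^\sharp|}{rh}+\sum_{|\beta|\le6}\Bigl(\frac{|\partial^\beta Z^\flat|}r+\frac{|\partial^\beta Z^\sharp|}{re^{-c\sqrt t}}+|\partial^\beta\varrho|\Bigr)\biggr).
\]
Let $z_*$ and $Z_*$ correspond to $(w,\varpi,U)=0$. By Lemma \ref{l:J}, the triples \eqref{Z} satisfy $\|z-z_*\|\lesssim T^{-1}$ if $\kappa$ is large.

The quantities $u^\flat$ and $A$ are expressed in terms of $Z^\flat$ and of the masses $\int_{s'<s}\varrho$ and $\int_{s'>s}\varrho$, so they make sense for all $z$ near $z_*$. Let $\cR(z)$ be the restriction of $(u\circ Z-u^\flat,\nabla u\circ Z-A)$ to $j\le t\le j+1$. We divide its first component by $r(j)$ and use the supremum norm.

\step{Step 1: Geometry}
Let $z$ be real with $\|z-z_*\|\le1$. After rescaling by $r$, each curve $Z(t,\cdot,s)$ is $C^6$-close to a circle, and $\det(\partial_sZ,\partial_\phi Z)=r^2h(1+o(1))$. So these curves are nested polar graphs, and $Z(t)$ is an embedding. Two points of its image are joined within the image by an arc of one curve followed by a radial segment, of total length comparable to their distance.

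Now let $z$ be complex, meaning that $\R^2$ is replaced by $\mathbb C^2$, with $\|z-z_*\|\le1$. Put $\psi=(Z-Z_*)\circ Z_*^{-1}$. The gradients of the coordinates $\phi$ and $s$ of $Z_*^{-1}$ are $O(\sqrt t/r)$ and $O(1/(rh))$. Hence $\psi$ has Lipschitz norm $O(T^{-3/2})$ in $(t,x)$. Extend it by Whitney's linear extension operator \cite[Chapter VI]{St}, cut it off in $|x|<1/4$, and set $\Psi=x+\psi$ on $\T^2$. For real $z$, $\Psi(t)$ is a bi-Lipschitz homeomorphism and $\Psi\circ Z_*=Z$.

\step{Step 2: A crude bound on the complex ball}
Change variables by $\Psi$ in \eqref{mild} and in its gradient. In the nonlinear terms, put one derivative on $\mathsf O$, so that they contain $u\otimes u$ and $u\cdot\nabla u$ respectively. We get integral equations for $u\circ\Psi$ and $\nabla u\circ\Psi$, with the bounded factor $\det\nabla\Psi$ and the kernels
\[
\nabla^l\mathsf O\bigl(\tau,\Psi(t,x)-\Psi(t-\tau,x')\bigr),\qquad l=0,1.
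\]
By Lemma \ref{l:oseen}, these kernels are holomorphic in $z$ and bounded by $Ce^{-10\tau}(\tau+|x-x'|^2)^{-1-l/2}$. In this bound we may replace $x'=Z_*(t-\tau)$ by $Z_*(t)$.

We have $|\dot Z|+|\ddot Z|\lesssim rt$, and the Jacobian of $Z_*$ is at least $e^{-C\sqrt t}$. So the source terms are $O(rt^{3/2})$ for $u\circ\Psi$ and $O(e^{C\sqrt t})$ for $\nabla u\circ\Psi$. The kernel with $l=1$ is integrable in $(\tau,x')$, and the first source is small. Picard's iteration therefore converges, uniformly in $z$, with
\begin{equation}\label{crude}
|u\circ\Psi|\le rt^2,\qquad|\nabla u\circ\Psi|\le e^{C\sqrt t}.
\end{equation}
By Lemma \ref{l:analytic}, $u^\flat/r$ and $A$ are holomorphic and polynomially bounded. Thus $\cR$ is holomorphic and $\|\cR\|\le e^{C\sqrt j}$ on the complex unit ball around $z_*$.

\step{Step 3: Smallness on the real ball}
We replace $Z(t-\tau)$ by $Z(t)$ in the kernel of the second term of \eqref{mild}. By Lemma \ref{l:oseen}, this changes $\nabla^l\mathsf O$, for $l=0,1$, by at most
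\[
Crt\,e^{-8\tau}\tau^{-3/4}|x-Z(t)|^{-l/2}.
\]
Since $\oint|x-Z|^{-1/2}\lesssim r^{-1/2}$, the resulting error is $O(r^{3/2}t^2)$ in $C^1(\T^2)$.

Next, split $(\varrho\ddot Z)(t-\tau)$ into its value at time $t$ and an increment, which is $O(rt\,\tau e^\tau)$. The increment produces a field with gradient $O(rt)$, because $\tau\|\nabla\mathsf O(\tau)\|_{L^\infty}$ is integrable. On the ring, we may thus replace $\mathsf O(\tau,x-Z)$ by $\mathsf O(\tau,0)$ in this field, at the cost $O(r^2t)$. This gives the memory term.

The value at time $t$ produces a superposition in $s'$ of steady potentials with kernel \eqref{stokeslet}. The part due to $\Phi_1$ is $O(r^2t)$ on the ring and has gradient $O(rt)$. After rescaling by $r$, the potential of each layer with kernel $\Phi$ has first and second derivatives $O(t)$ on either side of that layer, by Schauder estimates. The point $Z(t,\phi,s)$ lies outside the layer $s'$ if $s'<s$, and inside it if $s'>s$. It is within $O(re^{-c\sqrt t})$ of $Z(t,\phi,s')$. We may therefore use the corresponding one-sided traces at $Z(t,\phi,s')$. By Lemma \ref{l:analytic}, we may then replace $Z$ by $Z^\flat$ everywhere. What remains is exactly $u^\flat$ and $A$.

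These estimates also show that the linear part of \eqref{mild} has gradient $O(t)$ on $\T^2$. By \eqref{crude}, so does $u$. The nonlinear term is then $O(r^2t^4)$, and its gradient is $O(rt^3)$. Altogether, $\|\cR\|\le e^{-c'\sqrt j}$ on the real unit ball, for some $c'>0$.

\step{Step 4: Derivatives}
Let $z_1,z_2$ be real, of norm at most $\varepsilon<1/4$. Apply the two-constants theorem to $y\mapsto\cR(z_*+z_1+yz_2/(2\varepsilon))$ on the upper half of the unit disc. The harmonic measure of the semicircle at $y=2i\varepsilon$ is $O(\varepsilon)$. So there is $\varepsilon>0$, independent of $j$ and $T$, such that
\[
\|\cR(z)\|\le e^{-c'\sqrt j/2}\quad\hbox{for all complex $z$ with }\|z-z_*\|\le\varepsilon.
\]
If $z$ is given by \eqref{Z}, the symmetric $n$-linear Taylor coefficient of $\cR$ at $z$ thus has norm at most $(2e/\varepsilon)^ne^{-c'\sqrt j/2}$.

The map $\cR$ commutes with small translations of such a $z$ in $(t,\phi,s)$, because \eqref{mild} and \eqref{uflat} are autonomous and invariant under relabeling. So the Taylor series of $\cR(z)$ in $(t,\phi,s)$ is obtained by substituting that of $z$ into that of $\cR$. Set
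\[
\mathsf M_\beta=\beta!\prod_{i=1}^3\prod_{l=1}^{\beta_i}\max(l^9,j^4).
\]
As $\mathsf M_\beta/\beta!$ is supermultiplicative, the norm $\sum_\beta\|\partial^\beta\cdot\|/\mathsf M_\beta$ is submultiplicative on Taylor series. For $\beta\ne0$ we have $\mathsf M_\beta\ge j^4\beta!^{10}$ and $\mathsf M_\beta\ge j^{7|\beta|/2}\beta!^2$. Lemmas \ref{l:thick} and \ref{l:J} then give
\[
\sum_{\beta\ne0}\|\partial^\beta z\|/\mathsf M_\beta\lesssim j^{-1/2},\quad\hbox{whence}\quad\sum_\beta\|\partial^\beta\cR(z)\|/\mathsf M_\beta\le2e^{-c'\sqrt j/2}.
\]
Finally, $\mathsf M_\beta\le\beta!^{10}\exp(27j^{4/9})$. Summing over $j\ge T$, we see that $|R_0|_{2\kappa}+|R_1|_{2\kappa}\to0$ as $T\to\infty$. The argument applies equally to complex $(w,\varpi,U)$ of norm at most $3$. Cauchy's inequality gives the Lipschitz bound.
\end{proof}

\subsection{A monokinetic approximate solution}

\begin{prop}\label{p:app}
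Let $\omega_0$ be small. For some $T$, there are smooth embeddings $Z(t)$ of $\Sigma=\bS\times[0,1]$, $t\ge T$, and a solution $u$ of the Navier-Stokes system with force $-Z_\#(\ddot Z\fm)$ and mean $-\int\dot Z\,d\fm$, with the following properties.
\begin{enumerate}
\item[(i)] $\mathsf e:=\ddot Z+\dot Z-u\circ Z$ and each of its derivatives are $O(e^{-t^{3/2}})$.
\item[(ii)] Each derivative of $Z$, and each space derivative of $Z^{-1}$ and $u$, is bounded by $e^{o(t)}$.
\item[(iii)] $r^{-1}(Z-x_c)-\zeta$ tends to $0$ with all its derivatives. Here $x_c\to0$, $\dot x_c\sim2\omega_0r\sqrt t/(m\lambda)$, $|\ddot Z|\le C\omega_0r$ and $|\partial_t^3Z|\lesssim r$.
\item[(iv)] $\nabla u\circ Z$ and $\nabla\dot Z(\nabla Z)^{-1}$ are bounded by $5\omega_0$ and tend to $4\omega_0\sigma(s)\sin\phi\;(i\zeta)\otimes\zeta$.
\item[(v)] $\|u\|_{L^\infty}\le rt^2$ and $\|u-\int u\|_{L^2}\lesssim r$.
\end{enumerate}
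\end{prop}

\begin{proof}
Let $\mathcal N$ be the quadratic remainder in the expansion of $\cE(Y_*+\cJ w,\omega_*+\cJ\varpi)$ at $(Y_*,\omega_*)$. We solve in $\cB$ the system
\begin{equation}\label{fix}
\begin{aligned}
(w,\varpi)&=\cL^{-1}\cJ\bigl(R_0|_{s=0}-\cE_*-\mathcal N\bigr),\\
U&=\cL_h^{-1}\Bigl(\bigl(R_1+\chi_0(A[Y,b]-A_*)\bigr)(U_*+\cJ U)\Bigr).
\end{aligned}
\end{equation}
Take $K=8\kappa$. By \eqref{Estar} and Lemmas \ref{l:thick}, \ref{l:J} and \ref{l:analytic}, there is $C_0$ independent of $\kappa$ such that, on $\cB$,
\[
|\cE_*|_{2\kappa-C_0}+|\mathcal N|_{2\kappa-C_0}+|A[Y,b]-A_*|_{\kappa-C_0}\lesssim1,
\]
with the corresponding Lipschitz bounds. The operators $\cL^{-1}\cJ$ and $\cL_h^{-1}$ also lose a number of powers of $t$ that is independent of $\kappa$. Fix $\kappa$ large. By Proposition \ref{p:fluid}, the right side of \eqref{fix} then has size and Lipschitz constant $O(1/T)$. So it has a fixed point for large $T$.

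On $s=0$ we have $\mathsf e=r(\cE(Y,\omega)-R_0)$. The first equation of \eqref{fix} gives
\[
\cE(Y,\omega)-R_0=\cP(\cJ-1)w-(S[Y_*]+\cC)(\cJ-1)\varpi+(\cJ-1)(R_0-\cE_*-\mathcal N).
\]
On $\Sigma$, the second one gives $\partial_s\mathsf e=rh\,\cL_h(\cJ-1)U$. Thus (i) follows from \eqref{J2}.

Properties (iii) and (iv), and the bounds on $Z$ and $Z^{-1}$, follow from \eqref{Z}, Lemma \ref{l:thick} and Proposition \ref{p:fluid}. The force is then smooth, with derivatives bounded by $e^{o(t)}$. We get the rest of (ii) by differentiating \eqref{mild} repeatedly, since the highest nonlinear term carries the small factor $u$. Finally, (v) follows from \eqref{crude}, \eqref{mild} and $\|\mathsf O(\tau)\|_{L^2}\lesssim e^{-10\tau}\tau^{-1/2}$.
\end{proof}

\section{Construction of the solutions}\label{s:exact}

Fix $Z$ and $u$ as in Proposition \ref{p:app}, and set $\mathbf A=\nabla u\circ Z$. We work on $[T_1,\infty)$, and $o(1)$ refers to $T_1\to\infty$. Let $\cT F$ be the solution of $\ddot y+\dot y-\mathbf Ay=F$ given by Duhamel's formula from $t=\infty$. For small $\omega_0$, its kernel and each of its derivatives are bounded by $e^{1.01(t'-t)+o(t')}$ for $t'\ge t$. Hence, in every Sobolev space on $\Sigma$, $F=O(e^{-at})$ with $a>1.01$ implies $(y,\dot y,\ddot y)=O(e^{-at+o(t)})$.

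\subsection{The linearized system}
We consider the following problem for a divergence-free field $\tu$:
\begin{equation}\label{linVNS}
\begin{gathered}
\tu_t-\Delta\tu+\dv(u\otimes\tu+\tu\otimes u)+\nabla\widetilde P=-Z_\#(\ddot y\fm)+\dv Z_\#(\ddot Z\otimes y\,\fm)+F,\\
y=\cT(\tu\circ Z),\qquad\tu(T_1)\hbox{ is constant},\qquad\textstyle\int\tu\,dx\to0\hbox{ as }t\to\infty.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:linVNS}
Let $\omega_0$ be small and $T_1$ large. Problem \eqref{linVNS} has a linear solution operator, bounded on $L^2(e^{8t/3}dt\,dx)$. If $\|F\|_{H^{5/2}}\le e^{-1.4t}$, then
\[
\|\tu\|_{H^{17/4}}+\|\tu_t\|_{H^2}\le Ce^{-1.3t},
\]
with $C$ independent of $T_1$.
\end{lemma}

\begin{proof}
In this proof, norms and scalar products are those of $L^2(e^{8t/3}dt)$ with values in $L^2(\T^2)$ or $L^2(\fm)$. We take $\ddot y$ as the unknown, and recover $\dot y$ and $y$ by integration from infinity. Then $\|\dot y\|\le\frac34\|\ddot y\|$ and $\|y\|\le\|\ddot y\|$. Given $\ddot y$, write the solution of the fluid equation as
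\[
\tu=\bar u+u_1+u_2,\qquad\bar u=-\int\dot y\,d\fm-\int_t^\infty\!\!\int F\,dx\,dt'.
\]
Here $u_1$ and $u_2$ have mean zero and vanish at $T_1$, and $u_2$ solves the unsteady Stokes system with force $\dv Z_\#(\ddot Z\otimes y\,\fm)$.

\step{Step 1: The field $u_2$}
We claim that
\begin{equation}\label{u2}
\|u_2\|\lesssim\|\ddot y\|,\qquad\|u_2\circ Z\|\le(C\omega_0+o(1))\|\ddot y\|.
\end{equation}
By Lemma \ref{l:oseen}, the integrals of $|\nabla\mathsf O(\tau,x-Z)|$ against $dx$ and $r\,d\fm$ are $O(e^{-10\tau}\tau^{-1/2})$ and $O(e^{-10\tau}\tau^{-1})$. Schur's test gives the first bound.

For the second one, extend $y$ by zero for $t<T_1$. We replace $t-\tau$ by $t$ in Duhamel's formula, as in Step 3 of Proposition \ref{p:fluid}. The increment of $\ddot Z\otimes y$ over the lag $\tau$, divided by $r$, has norm $O(\tau^{1/2}e^{2\tau}\|\ddot y\|)$. Moreover,
\[
\tau^{1/2}|\nabla\mathsf O(\tau,x)|+\tau|\nabla^2\mathsf O(\tau,x)|\lesssim e^{-10\tau}\tau^{-3/4}|x|^{-1/2}.
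\]
By Schur's test, the error is $O(r(T_1)^{1/2})\|\ddot y\|$. The same holds for the contribution of $\Phi_1$. We are left with the kernel $\nabla\Phi$ acting between the curves $Z(t,\cdot,s')$ and $Z(t,\cdot,s)$. Since $|\ddot Z|\,d\phi$ is at most $C\omega_0$ times arc length, Lemma \ref{l:david} and integration in $s,s'$ give \eqref{u2}.

\step{Step 2: The mean}
For $t\ge T_1$, the particles stay in a disc of radius $o(1)$ around $0$. Points have zero capacity in the plane. Thus, for any unit vector $\mathbf a$, a logarithmic cutoff of the stream function of $\mathbf a$ gives a divergence-free field of mean zero, equal to $\mathbf a$ on that disc, whose $H^1$ norm is $o(1)$. We test the equation of $u_1$ against it and integrate from infinity. This yields
\begin{equation}\label{mean}
\|\bar u\|\le o(1)\bigl(\|\nabla u_1\|+\|\tu\|\bigr)+C\|F\|.
\end{equation}
Note also that $\|\tu\|\lesssim\|\ddot y\|+\|\nabla u_1\|+\|F\|$.

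\step{Step 3: Coercivity}
The first eigenvalue of the Stokes operator is $4\pi^2$, and $\|u\|_{L^\infty}=o(1)$. So the weighted energy inequality for $u_1$ reads
\[
\tfrac12\|\nabla u_1\|^2+(\ddot y,u_1\circ Z)\le o(1)\|\tu\|^2+C\|F\|^2.
\]
We also have $(\ddot y,\ddot y+\dot y)\ge\frac14\|\ddot y\|^2$. With \eqref{u2} and \eqref{mean}, we obtain
\begin{equation}\label{coercive}
(\ddot y,\ \ddot y+\dot y-\mathbf Ay-\tu\circ Z)\ge\tfrac18\|\ddot y\|^2+\tfrac14\|\nabla u_1\|^2-C\|F\|^2.
\end{equation}
For any $T_2>T_1$, the Lax-Milgram lemma provides $\ddot y$, supported in $[T_1,T_2]$, such that $\ddot y+\dot y-\mathbf Ay=\tu\circ Z$ on that interval. By \eqref{coercive}, we may pass to a weak limit as $T_2\to\infty$. The same inequality gives uniqueness in the class $\|\ddot y\|+\|\nabla u_1\|<\infty$, hence linearity.

\step{Step 4: Regularity}
By Proposition \ref{p:app}\,(ii), each of the following implications costs only a factor $e^{o(t)}$. First, the force in \eqref{linVNS} is in $L^2_tH^{-1}$, so $\tu\in L^2_tH^1$. If $\tu\in L^2_tH^k$, then $y$ and $\ddot y$ are in $L^2_tH^k$, and all source terms other than $F$ are in $L^2_tH^{k-1}$. After finitely many steps, $\tu\in L^2_tH^{9/2}\cap L^\infty_tH^{7/2}$. The whole source is then in $L^\infty_tH^{5/2}$, which gives the stated bound.
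\end{proof}

\subsection{Proof of Theorem \ref{main}}
\leavevmode

\step{Step 1: Spreading in velocity}
The equation $B_1=-\int_t^\infty e^{t-t'}(\mathbf A-B_1^2)\,dt'$ has a solution with $|B_1|\le10\omega_0$, whose derivatives are bounded by $e^{o(t)}$. Define a matrix $\Xi$ by $\dot\Xi=(B_1-\Id)\Xi$ and $\Xi(T)=\Id$. Then
\[
\ddot\Xi+\dot\Xi=\mathbf A\Xi,\qquad\Xi^{-1}=O(e^{1.01t}),\qquad(\Xi,\dot\Xi,\ddot\Xi)=O(e^{-0.99t})\hbox{ in every }C^k(\Sigma).
\]
Let $\mathfrak p$ be an even probability measure with smooth density, compactly supported in the unit disc. We look for a fluid velocity $u+\tu$ and trajectories
\[
X=Z+d,\qquad d=\Xi\,\mathsf v+y(t,\phi,s,\mathsf v),
\]
where the labels $(\phi,s,\mathsf v)$ are distributed according to $\fm\otimes\mathfrak p$.

\step{Step 2: The fixed point}
Let $\tu\in C([T_1,\infty);H^4)$ be divergence free, with $\|\tu\|_{H^4}\le e^{-5t/4}$. The equation $\ddot X+\dot X=(u+\tu)\circ X$ holds if
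\begin{equation}\label{traj}
y=\cT\bigl(\tu\circ X+(u\circ X-u\circ Z-\mathbf Ad)-\mathsf e\bigr).
\end{equation}
For each $\mathsf v$, the right side preserves the set $\|y\|_{H^4}\le e^{-1.2t}$. It is a contraction there for the weighted supremum norm. So \eqref{traj} has a solution, and $(d,\ddot d)=O(e^{-0.99t})$ in $H^4$. Moreover, $y-\cT(\tu\circ Z)$ and its second time derivative are $O(e^{-1.95t})$ in $H^3$.

Define $F[\tu]$ by requiring that the right side of \eqref{linVNS}, evaluated at $\cT(\tu\circ Z)$, be equal to
\begin{equation}\label{force}
Z_\#(\ddot Z\fm)-\int X_\#(\ddot X\fm)\,d\mathfrak p(\mathsf v)-\dv(\tu\otimes\tu).
\end{equation}
Let $n_0$ be the density of $Z_\#\fm$, and view $d$ and $\ddot X$ as functions of $x=Z$. The density of $X_\#(\ddot X\fm)$ is
\[
\frac{n_0\ddot X}{\det(\Id+\nabla d)}\circ(x+d)^{-1}.
\]
Up to a factor $e^{o(t)}$, the remainder in its first-order expansion at $d=0$ is linear in $\|(d,\ddot d)\|_{H^4}$ when measured in $H^3$, and quadratic when measured in $H^2$. The terms linear in $\Xi\mathsf v$ vanish after integration against $\mathfrak p$. Hence
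\[
\|F[\tu]\|_{H^3}\le e^{-0.95t},\qquad\|F[\tu]\|_{H^2}\le e^{-1.9t},\qquad\hbox{and so}\quad\|F[\tu]\|_{H^{5/2}}\le e^{-1.4t}.
\]
By Lemma \ref{l:linVNS}, solving \eqref{linVNS} with source $F[\tu]$ maps our ball into a compact subset of itself, for $T_1$ large. This map is continuous for the weighted $L^2$ norm, hence for the norm of the ball. Schauder's theorem provides a fixed point.

The measure $f(t)=(X,\dot X)(t)_\#(\fm\otimes\mathfrak p)$ solves the Vlasov equation with field $u+\tu$. Its drag force is $-X_\#(\ddot X\,\fm\otimes\mathfrak p)$. Therefore $(f,u+\tu)$ solves \eqref{VNS} on $[T_1,\infty)$.

\step{Step 3: Smoothness}
Suppose that $\tu=O(e^{-5t/4+o(t)})$ in $H^k$, with $k\ge4$. By \eqref{traj}, the same holds for $(y,\dot y,\ddot y)$. By the above cancellation, it holds for \eqref{force} in $H^{k-1}$. Parabolic smoothing then gives it for $\tu$ in $H^{k+1/2}$. So it holds for all $k$. Differentiating \eqref{traj} in $\mathsf v$, we get it for all derivatives of $(y,\dot y)$ with respect to the labels.

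Multiply the Jacobian matrix of $(\phi,s,\mathsf v)\mapsto(X,\dot X)$ on the right by $\operatorname{diag}((\nabla Z)^{-1},\Xi^{-1})$. Up to a term that tends to zero as $t\to\infty$, the result is
\[
\begin{pmatrix}\Id&\Id\\\nabla\dot Z(\nabla Z)^{-1}&B_1-\Id\end{pmatrix}=\begin{pmatrix}\Id&\Id\\0&-\Id\end{pmatrix}+O(\omega_0).
\]
For large $t$, the measure $f(t)$ is thus the image of a smooth compactly supported density by a local diffeomorphism. Hence $f(t)\in C_c^\infty(\T^2\times\R^2)$, and the solution is smooth.

\step{Step 4: Asymptotics}
The total momentum is constant and tends to zero, so $u_\infty=0$. By Proposition \ref{p:app}, $\dot X=\dot x_c+O(r)$, and $u+\tu=-M\dot x_c+O(r)$ in $L^2$. Therefore
\[
\cH(t)\sim\tfrac12M(1+M)\,\dot x_c^2\sim\frac{2M(1+M)\,\omega_0^2r_0^2}{m^2\lambda^2}\;t\,e^{-2\lambda\sqrt t}.
\]
The corrections $d$ and $\tu$ are exponentially small, so (ii) and (iii) of Theorem \ref{main} follow from (iii) and (iv) of Proposition \ref{p:app}. By \eqref{balance}, there are arbitrarily large times $t_0$ at which $\cH+\|\nabla(u+\tu)\|_{L^2}^2\le\eta$. We take one of them as the initial time. Since $\sqrt{t+t_0}-\sqrt t\to0$, this does not change the asymptotics. \qed

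\appendix

\section{Technical lemmas}

\begin{lemma}\label{l:ode}
Let $\dot w=aw+F$, where the operators $a(t)$ satisfy $\sum_k\sup_t\|\partial_t^ka\|/k!^{10}<\infty$. In either of our Gevrey norms, $w$ is controlled by the norm of $F$ and by the part of its own norm that contains no time derivative. For $|\cdot|_\kappa$, the assumption on $a$ is understood as $|a|_0<\infty$.
\end{lemma}

\begin{proof}
Let $x_k$, $a_k$ and $F_k$ be the parts of the norms with $k$ time derivatives. Leibniz's rule gives $x_{k+1}\le(k+1)^{-10}(\sum_{l\le k}a_lx_{k-l}+F_k)$. We bound finitely many terms by induction, and absorb the others after summation.
\end{proof}

\begin{lemma}\label{l:J}
There is a linear operator $\cJ$, with values in functions supported in $t\ge T+1$, with the following properties for $0\le\kappa\le T$. For each $\beta$ there is $C_\beta$, independent of $\kappa$, such that
\begin{equation}\label{J1}
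|\partial^\beta\cJ w|_{\kappa-C_\beta}+\|\partial^\beta\cJ w\|_{\kappa-C_\beta}\lesssim\min(|w|_\kappa,\|w\|_\kappa),
\end{equation}
the norms $\|\cdot\|$ being omitted if $w$ depends on $s$. If the right side is finite, then
\begin{equation}\label{J2}
\partial^\beta(\cJ-1)w=O(e^{-2t^{3/2}})\quad\hbox{as }t\to\infty.
\end{equation}
Finally, for functions of $t$ alone and with a constant independent of $\kappa$,
\begin{equation}\label{KJ}
\|\cK\cJ\varpi\|_\kappa\lesssim\min\bigl(\|\varpi\|_{\kappa+1/4},\ \|\varpi\|_\kappa+\|\dot\varpi\|_\kappa\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t)=\sigma(t+1)-\sigma(t)$ and $\widetilde\chi(t)=\sigma(t+2)\sigma(2-t)$. Let $\Pi_j$ be a smooth even Fourier cutoff at frequency $j^{20}$ in all variables. Set
\[
\cJ w=\sum_{j\ge T+2}\chi(\cdot-j)\,\Pi_j\bigl(\widetilde\chi(\cdot-j)w\bigr).
\]
The sum $\sum_k|n|^k/k!^{10}$ equals $e^{g(n)}$ up to a factor bounded by a power of $1+|n|$. So \eqref{J1} follows from Bernstein's inequalities. They also bound the $j$-th piece of $(\cJ-1)w$ by $(Ck^{10}j^{-20})^k$ for every $k$. We obtain \eqref{J2} by taking $k$ close to $j^{3/2}$.

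Since the supports have bounded overlap, $\cJ$ is bounded for $\|\cdot\|_\kappa$, and $\|\partial_t\cJ\varpi\|_\kappa\lesssim\|\varpi\|_\kappa+\|\dot\varpi\|_\kappa$. For $w$ supported in $t\ge T+1$, the parenthesis in the definition of $\cK w$ has norm at most
\[
Ce^{2\tau}\min\bigl(\|w\|_\kappa,\ \tau(\|w\|_\kappa+\|\dot w\|_\kappa)\bigr).
\]
As $\mathsf k(\tau)\lesssim e^{-10\tau}/\tau$, the second bound in \eqref{KJ} follows. For the first one and $\tau\le1$, split the sum defining $\cJ\varpi$ at $j=\tau^{-1/40}$. The two parts contribute $O(\tau^{1/2})\|\varpi\|_\kappa$ and $O(\tau^{1/160})\|\varpi\|_{\kappa+1/4}$.
\end{proof}

\begin{lemma}\label{l:analytic}
The quantities $S[Y]b$ and $A^\pm$ are linear in $b$, and are convergent power series in $Y-\zeta$ near $0$. This holds in the algebra with norm $|\cdot|_0$ and in the spaces $C^k$, with a loss of at most two derivatives in $\phi$. In the first case, the weights $t^\kappa$ of the arguments multiply.
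\end{lemma}

\begin{proof}
Write $\phi'=\phi+\alpha$ and $Y(\phi)-Y(\phi')=\zeta(1-e^{i\alpha})Q_\alpha(\phi)$. In any of these translation-invariant algebras, $Q_\alpha-1$ and $\partial_\alpha Q_\alpha$ are bounded by two derivatives of $Y-\zeta$. The kernel of $S[Y]$ is $-\log|1-e^{i\alpha}|^2$ plus an analytic function of $(Q_\alpha,\bar Q_\alpha)$. The traces $A^\pm$ consist of a local term and of the principal value of the integral of $(1-e^{i\alpha})^{-1}$ times such a function, applied to $b(\phi+\alpha)$. It suffices to subtract the value of the last two factors at $\alpha=0$.
\end{proof}

\begin{lemma}\label{l:oseen}
If $x\in[-\frac12,\frac12]^2$, $z\in\mathbb C^2$ and $|z|\le(|x|+\sqrt\tau)/10$, then
\[
|\nabla^l\mathsf O(\tau,x+z)|\le C_l\,e^{-10\tau}(\tau+|x|^2)^{-1-l/2}.
\]
\end{lemma}

\begin{proof}
For $\tau\ge1$, use the Fourier series. For $\tau\le1$, write $\mathsf O=(\Gamma-1)\Id+\int_\tau^\infty\nabla^2\Gamma\,d\tau'$, where $\Gamma$ is the periodic heat kernel. Its expression as a sum of Gaussians gives $|\nabla^l\Gamma(\tau',x+z)|\lesssim\tau'^{-1-l/2}e^{-c|x|^2/\tau'}$ for $\tau\le\tau'\le1$. We integrate this bound in $\tau'$.
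\end{proof}

We also used the following theorem of David (see \cite{Dv1} and \cite[Part III]{Dv2}).

\begin{lemma}\label{l:david}
Let $\mathsf K$ be smooth on $\R^2\setminus\{0\}$, odd and homogeneous of degree $-1$. Let $\Gamma_1,\Gamma_2$ be disjoint curves whose length in any disc of radius $\rho$ is at most $C_1\rho$. Then $w\mapsto\int_{\Gamma_1}\mathsf K(\cdot-y)w(y)\,|dy|$ maps $L^2(\Gamma_1)$ to $L^2(\Gamma_2)$, with a norm bounded in terms of $\mathsf K$ and $C_1$ only.
\end{lemma}

\end{document}
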